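\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thmInt}{Theorem}
\renewcommand{\thethmInt}{\Alph{thmInt}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\spc}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\iso}{\cong}
\newcommand{\id}{\mathrm{id}}
\newcommand{\comp}{\circ}
\newcommand{\mor}[1]{\xrightarrow{#1}}
\newcommand{\K}{\Bbbk}
\newcommand{\CC}{\mathbb{C}}
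\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Db}{\mathbf{D}^b}
\newcommand{\so}{\mathcal{O}}
\newcommand{\ka}{\mathcal{A}}
\newcommand{\ke}{\mathcal{E}}
\newcommand{\kg}{\mathcal{G}}
\newcommand{\km}{\mathcal{M}}
\newcommand{\kx}{\mathcal{X}}
\newcommand{\ky}{\mathcal{Y}}

\begin{document}

\title[Fully faithful endofunctors are equivalences]{Fully faithful endofunctors of derived categories of smooth projective varieties are equivalences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every nonzero full exact endofunctor of the bounded derived category of a smooth projective variety over a field of characteristic zero is an equivalence, as conjectured by Canonaco and Stellari. In particular, two such varieties whose derived categories embed into each other are derived equivalent. More generally, if $X$ and $Y$ are birational smooth complex projective varieties with $K_X\ge K_Y$, then every fully faithful exact functor $\Db(X)\to\Db(Y)$ is an equivalence. The proof studies the dynamics of a correspondence between the total spaces of the canonical bundles, which we attach to the Fourier-Mukai kernel.
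\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ and $Y$ be smooth projective varieties over a field $\K$, and let $p$ and $q$ be the projections of $X\times Y$. Every $\ke\in\Db(X\times Y)$ is the \emph{kernel} of a \emph{Fourier-Mukai functor}
\[
\Phi_\ke(-):=\R q_*\big(\ke\otimes p^*(-)\big)\colon\Db(X)\to\Db(Y).
\]
By Orlov's representability theorem \cite{Or}, all fully faithful exact functors have this form. The same holds for full exact functors, because a nonzero one is automatically faithful \cite{COS}. For arbitrary exact functors the statement fails \cite{RVN}, and Canonaco and Ornaghi \cite{CO} recently showed that it fails already for $X=\PP^2$ and $Y=\PP^1$.

Having a kernel, however, does not answer one of the first questions about fully faithful functors: can $\Db(X)$ be equivalent to a proper full triangulated subcategory of itself? In their list of open problems on Fourier-Mukai functors, Canonaco and Stellari conjectured that it cannot (see \cite[\S 6]{CS}). This is true when $\omega_X$ is trivial, by a criterion of Bridgeland \cite{Br}. In general, the orthogonal to the image of a fully faithful endofunctor has vanishing Hochschild homology, by additivity \cite{Ku}. This does not settle the question, since nonzero admissible subcategories with this property exist \cite{GO}, even on rational surfaces \cite{Kr}. Our main result proves the conjecture in characteristic zero, with no restriction on the dimension or on the canonical bundle.

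\begin{thmInt}\label{thmendo}
Let $X$ be a smooth projective variety over a field of characteristic zero. Then every nonzero full exact functor $\Db(X)\to\Db(X)$ is an equivalence.
\end{thmInt}

It follows that the existence of a fully faithful functor defines a partial order on the derived equivalence classes of smooth projective varieties (see Corollary \ref{CB}). Bondal and Orlov \cite{BO2} and Kawamata \cite{Ka1,Ka2} proposed to compare this relation with the order given by canonical divisors. Given birational smooth projective varieties $X$ and $Y$, we write $K_X\ge K_Y$ if there are a smooth projective variety $M$ and birational morphisms $M\to X$ and $M\to Y$ such that $K_{M/Y}-K_{M/X}$ is effective. If this divisor is zero, $X$ and $Y$ are called \emph{K-equivalent}. We deduce Theorem \ref{thmendo} from the case $X=Y$ of the following result.

\begin{thmInt}\label{thmK}
Let $X$ and $Y$ be birational smooth complex projective varieties with $K_X\ge K_Y$, and let $\Phi\colon\Db(X)\to\Db(Y)$ be a fully faithful exact functor. Then $\Phi$ is an equivalence, and $X$ and $Y$ are K-equivalent.
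\end{thmInt}

Thus, to prove that two K-equivalent varieties are derived equivalent, it is enough to construct an embedding in one direction. Moreover, the derived category of a smooth minimal model is a minimal element among those of the smooth projective varieties birational to it (see Corollary \ref{minimal}).

The closest earlier results that we know of are the following. Kawamata \cite{Ka1} compared $K_X$ and $K_Y$ on the support of the kernel of an equivalence, using the fact that equivalences commute with Serre functors. Olander \cite{Ol} proved that a fully faithful functor $\Db(X)\to\Db(Y)$ can exist only if $\dim X\le\dim Y$. Li, Lin and Zhao \cite{LLZ} showed that $X$ and $Y$ are then birational if the functor sends some skyscraper sheaf to a skyscraper sheaf, or if $\dim X=\dim Y$ and $\omega_X$ is ample and has a nonzero section.

The last step in the proof of Theorem \ref{thmK} is a purely geometric recurrence theorem.

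\begin{thmInt}\label{thmrec}
Let $P$ be a complex projective variety and let $R\subseteq P\times P$ be a closed subset containing the diagonal. Assume that all the fibres of both projections $R\to P$ are connected. Then for every $(u,v)\in R$ there are points $v=u_0,u_1,\dots,u_j=u$ such that $(u_i,u_{i+1})\in R$ for $0\le i<j$.
\end{thmInt}

Here is an outline of the argument when $X=Y$. A fully faithful functor $\Phi=\Phi_\ke$ commutes with Serre functors up to a morphism $\ke\otimes p^*\omega_X\to\ke\otimes q^*\omega_X$, which a priori is not invertible. The eigenvalues of this morphism define a self-correspondence $R$ of the projective completion $P$ of the total space of $\omega_X$. All the fibres of $R$ are connected, and the divisor at infinity $H\subset P$ satisfies $R^{-1}(H)\subseteq H$. It turns out that $\Phi$ is an equivalence as soon as $R(H)\subseteq H$.

A trace computation shows that some component of $R$ dominates both factors (Proposition \ref{dominant}). From this we deduce that $R$ permutes the general fibres of a fibration of an open subset of $P$ into projective varieties with trivial canonical bundle (Proposition \ref{fibration}). A volume argument on the base of the fibration then shows that some power $R^N$ contains a correspondence $T$ which preserves $H$ in both directions. Finally, Theorem \ref{thmrec}, applied to $T^{-1}\comp R^N$, turns the backward invariance of $H$ into forward invariance.

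\subsection*{Conventions and content of the paper}

Varieties are integral. Unless otherwise stated they are defined over $\CC$, and points are closed points. Functors are linear over the base field. Tensor products, duals, pullbacks and restrictions of complexes are derived.

In Section \ref{sec:spec} we define the spectrum of the kernel of a fully faithful functor and establish its basic properties; the proof of Proposition \ref{dominant} is postponed to Appendix \ref{app:dom}. Sections \ref{sec:corr} and \ref{sec:anti} do not involve derived categories. The first one contains the proof of Theorem \ref{thmrec} and the statement of Proposition \ref{fibration}, which is proved in Appendix \ref{app:fib}. The second one contains the volume argument. Theorems \ref{thmK} and \ref{thmendo} are proved in Sections \ref{sec:thmK} and \ref{sec:thmendo}.

\section{Kernels and their spectra}\label{sec:spec}

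We begin with a version for complexes of the spectral construction of \cite{BNR}. Let $L$ be a line bundle on a smooth variety $V$, let $\pi\colon\Tot(L)\to V$ be its total space, and let $\lambda$ be the tautological section of $\pi^*L$. A \emph{Higgs pair} $(F,\theta)$ consists of an object $F\in\Db(V)$ and a morphism $\theta\colon F\to F\otimes L$. We choose a distinguished triangle
\begin{equation}\label{eq:spectral}
\pi^*(F\otimes L^{-1})\mor{\lambda-\theta}\pi^*F\longrightarrow\widetilde F\longrightarrow\pi^*(F\otimes L^{-1})[1],
\end{equation}
and we call $\spc(\theta):=\Supp\widetilde F$ the \emph{spectrum} of $\theta$. A point $(v,\lambda)$ belongs to $\spc(\theta)$ if and only if $\lambda$ is an eigenvalue of $\theta$ on $H^*(F|_v)$. Hence the spectrum is compatible with pullbacks, and it does not change if $\theta$ is replaced by its transpose $F^\vee\to F^\vee\otimes L$.

\begin{lem}\label{higgs}
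Let $(F,\theta)$ be a Higgs pair.
\begin{enumerate}
\item The Higgs pairs $(F,\theta)$ and $(\pi_*\widetilde F,\lambda)$ are isomorphic, and $\spc(\theta)$ is finite over $V$ with image $\Supp F$.
\item If $F$ is indecomposable, then $\spc(\theta)$ is connected.
\item If a connected component of $\spc(\theta)$ is disjoint from the zero section, then $(F,\theta)$ has a nonzero direct summand $(F',\theta')$ with $\theta'$ invertible.
\end{enumerate}
\end{lem}

\begin{proof}
Being monic in $\lambda$, the morphism $\lambda-\theta$ is injective on cohomology sheaves. Its cokernel $H^i(\widetilde F)$ is therefore the sheaf $H^i(F)$, regarded as a module over $\pi_*\so=\bigoplus_{r\ge0}L^{-r}$ by means of $H^i(\theta)$. So $\spc(\theta)$ is finite over $V$ with image $\Supp F$, and the morphism $F\to\pi_*\widetilde F$ adjoint to the second arrow of \eqref{eq:spectral} is an isomorphism. It intertwines $\theta$ and $\lambda$ because the first two arrows of \eqref{eq:spectral} compose to zero. This proves (1). The other parts follow, since $\widetilde F$ splits according to the connected components of its support.
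\end{proof}

In the rest of this section $X$ and $Y$ are smooth projective varieties of the same dimension $n>0$, and $\Phi=\Phi_\ke\colon\Db(X)\to\Db(Y)$ is fully faithful. We set $\ke_x:=\Phi(\so_x)$, the restriction of $\ke$ to $\{x\}\times Y$. The right and left adjoints $\Phi^R$ and $\Phi^L$ have kernels
\[
\ke_R=\ke^\vee\otimes p^*\omega_X[n],\qquad\ke_L=\ke^\vee\otimes q^*\omega_Y[n],
\]
and the units and counits are induced by morphisms of kernels (see \cite{CW} or \cite{AL}). The unit $\id\to\Phi^R\Phi$ is invertible, hence so is the corresponding morphism of kernels. Therefore the composition
\[
\rho\colon\Phi^R\longrightarrow\Phi^R\Phi\Phi^L\iso\Phi^L
\]
is induced by a morphism $\ke_R\to\ke_L$. By the triangle identities, for every $F\in\Db(Y)$ the morphism $\Phi(\rho_F)$ is the composition
\begin{equation}\label{eq:rho}
\Phi\Phi^R(F)\longrightarrow F\longrightarrow\Phi\Phi^L(F)
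\end{equation}
of the counit and the unit. In particular, $\rho_F$ is invertible if $F$ is in the essential image of $\Phi$. Transposing $\ke_R\to\ke_L$, we obtain a morphism
\[
\tau\colon\ke\to\ke\otimes p^*\omega_X^{-1}\otimes q^*\omega_Y.
\]
We denote by $\tau_x$ its restriction to $\{x\}\times Y$.

\begin{definition}
The \emph{spectrum} of $\Phi$ is $\Sigma:=\spc(\tau)$. We write its points as triples $(x,y,\lambda)$, where $\lambda\colon\omega_X|_x\to\omega_Y|_y$ is a linear map. We denote by $\Sigma_x$ and $\Sigma^y$ the fibres of $\Sigma$ over $x\in X$ and $y\in Y$, and we set
\[
Z:=\{y\in Y\mid(x,y,0)\in\Sigma\text{ for some }x\in X\}.
\]
\end{definition}

By Lemma \ref{higgs}, $\Sigma$ is projective. Hence $Z$ is closed.

\begin{prop}\label{dominant}
There is an irreducible component of $\Sigma$ which maps onto both $X$ and $Y$ and is not contained in the zero section.
\end{prop}

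The proof is given in Appendix \ref{app:dom}.

\begin{lem}\label{fibres}
Let $x\in X$ and $y\in Y$.
\begin{enumerate}
\item $\tau_x\ne0$, and $\Sigma_x$ is nonempty and connected.
\item If $y\notin Z$, then $\Sigma^y$ is nonempty and connected, and $\so_y$ is in the essential image of $\Phi$.
\item If $y\in Z$, then every connected component of $\Sigma^y$ meets the zero section.
\end{enumerate}
In particular, $\Phi$ is an equivalence if $Z=\emptyset$.
\end{lem}

\begin{proof}
If $\tau_x=0$, then by base change the restriction of $\rho_F$ to $x$ vanishes for every $F\in\Db(Y)$. This is absurd for $F=\ke_x$, since $\rho_F$ is then an isomorphism between two copies of $\so_x$. As $\End(\ke_x)=\CC$, the rest of (1) follows from Lemma \ref{higgs}.

The set $\Sigma^y$ is nonempty by Proposition \ref{dominant}, and it is the spectrum of
\[
\rho_{\so_y}\colon\Phi^R(\so_y)\to\Phi^L(\so_y)\iso\Phi^R(\so_y)\otimes\omega_X^{-1}.
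\]
Suppose that one of its connected components is disjoint from the zero section. By Lemma \ref{higgs}, $\rho_{\so_y}$ has a direct summand which is an isomorphism $F'\to F'\otimes\omega_X^{-1}$ with $F'\ne0$. By \eqref{eq:rho}, the image of this isomorphism under $\Phi$ factors through $\so_y$. Hence $\Phi(F')$ is a nonzero direct summand of $\so_y$, and so $\so_y\iso\Phi(F')$. It follows that $\Phi^R(\so_y)\iso F'$ has endomorphism ring $\CC$. Thus $\Sigma^y$ is connected, and $y\notin Z$. This proves (2) and (3).

Finally, assume that $Z=\emptyset$. For every $F\in\Db(Y)$ the cone of $\Phi\Phi^R(F)\to F$ is right orthogonal to the image of $\Phi$, hence to all shifts of skyscraper sheaves. So it is zero.
\end{proof}

We also need to lift $\ke$ to the total spaces $\kx:=\Tot(\omega_X)$ and $\ky:=\Tot(\omega_Y)$. Let $a$ and $a'$ be the tautological sections of the pullbacks of $\omega_X$ and $\omega_Y$ to $\kx\times\ky$. Omitting pullbacks from the notation, we define $\ka\in\Db(\kx\times\ky)$ as a cone of
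\[
a'-a\tau\colon\ke\otimes\omega_Y^{-1}\to\ke.
\]
Its support is
\begin{equation}\label{eq:suppA}
\Supp\ka=\big\{\big((x,a),(y,\lambda a)\big)\mid(x,y,\lambda)\in\Sigma,\ a\in\omega_X|_x\big\}.
\end{equation}
For $u=(x,a)\in\kx$, the restriction $\ka_u\in\Db(\ky)$ is the object associated by \eqref{eq:spectral} with the Higgs pair $(\ke_x,a\tau_x)$. In particular, $\ka_u\ne0$.

\begin{lem}\label{orth}
Let $u_1,u\in\kx$. Then $\Ext^i(\ka_{u_1},\ka_u)=0$ unless $u_1=u$ and $0\le i\le n+1$.
\end{lem}

\begin{proof}
Write $u_1=(x_1,a_1)$ and $u=(x,a)$. By \eqref{eq:spectral} and Lemma \ref{higgs} there is a long exact sequence
\[
\cdots\to\Ext^i(\ka_{u_1},\ka_u)\to\Ext^i(\ke_{x_1},\ke_x)\mor{d}\Ext^i(\ke_{x_1},\ke_x\otimes\omega_Y)\to\cdots,
\]
where $d(\phi)=a\tau_x\comp\phi-\phi\comp a_1\tau_{x_1}$. By full faithfulness and Serre duality, the source and the target of $d$ vanish unless $x_1=x$ and $0\le i\le n$. It remains to prove that $d$ is bijective when $x_1=x$ and $a_1\ne a$.

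In this case $\Ext^*(\ke_x,\ke_x)=\Phi(\Ext^*(\so_x,\so_x))$ is an exterior algebra on $n$ generators. Its elements commute with $\tau_x$, which is the value at $\so_x$ of the morphism of exact functors $\Phi(-\otimes\omega_X)\to\Phi(-)\otimes\omega_Y$ induced by $\tau$. So $d(\phi)=(a-a_1)\tau_x\comp\phi$. If $\phi\ne0$, there is $\psi$ such that $\phi\comp\psi$ spans $\Ext^n(\ke_x,\ke_x)$. Since $\tau_x$ is a nonzero element of the Serre dual of this line, $\tau_x\comp\phi\comp\psi\ne0$. Thus $d$ is injective. It is then bijective, because its source and its target both have dimension $\binom ni$.
\end{proof}

\section{Biconnected correspondences}\label{sec:corr}

A \emph{correspondence} from a projective variety $P$ to a projective variety $P'$ is a closed subset $R\subseteq P\times P'$. For $C\subseteq P$ we set
\[
R(C):=\{u'\in P'\mid(u,u')\in R\text{ for some }u\in C\}.
\]
We denote by $R^{-1}$ the transpose of $R$. Correspondences are composed as relations, so that $(R'\comp R)(C)=R'(R(C))$. If $P=P'$, this defines $R^j$ for all $j\in\ZZ$, where $R^0$ is the diagonal and $R^{-j}=(R^{-1})^j$ for $j>0$.

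\begin{definition}
A correspondence $R$ is \emph{biconnected} if $R(u)$ and $R^{-1}(u')$ are nonempty and connected for all $u\in P$ and $u'\in P'$. It is \emph{dominant} if one of its irreducible components maps onto both $P$ and $P'$.
\end{definition}

\begin{remark}\label{zariski}
If $R$ is biconnected and $C$ is closed and connected, then so is $R(C)$. Hence biconnected correspondences are closed under composition, and the same is clearly true for dominant ones. Suppose that $P$ and $P'$ are normal and that $R$ is irreducible and dominant. By Zariski's connectedness theorem, $R$ is then biconnected as soon as the general fibres of its two projections are connected.
\end{remark}

We will use generic points in the sense of Weil. Let $k\subset\CC$ be a countable algebraically closed subfield and let $V$ be a variety defined over $k$. The \emph{$k$-locus} of $u\in V$ is the smallest closed subset defined over $k$ which contains $u$. It is irreducible, and its dimension is the transcendence degree $\dim(u/k)$ of $k(u)$ over $k$. The point $u$ is \emph{$k$-generic} in $V$ if its $k$-locus is $V$. Such points exist, and $\Aut(\CC/k)$ permutes them transitively. If an irreducible closed subset of $V$ contains a $k$-generic point of $V$, then its very general point is $k$-generic in $V$ as well.

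Given a correspondence $R$ from $P$ to itself, we write $u\to v$ if $(u,v)\in R^j$ for some $j\ge0$.

\begin{lem}\label{return}
Let $R\subseteq P\times P$ be a correspondence and let $V\subseteq P$ be a closed subvariety, with $P$, $R$ and $V$ defined over $k$. Let $y_0$ be $k$-generic in $V$, and let $C\subseteq V\cap R^j(y_0)$ be an irreducible closed subset containing $y_0$, for some $j\ge0$. Then $y\to y_0$ for every $y\in C$.
\end{lem}

\begin{proof}
Enlarging $C$ and changing $j$, we can assume that $C$ is maximal among the irreducible closed subsets of $V$ which are contained in $R^i(y_0)$ for some $i\ge0$. Let $k_1\supseteq k$ be a countable algebraically closed field over which $y_0$ and $C$ are defined, and let $y$ be $k_1$-generic in $C$. The $k$-locus of $y$ contains $y_0$, so $y$ is $k$-generic in $V$. Hence $y=\sigma(y_0)$ for some $\sigma\in\Aut(\CC/k)$, and
\[
y\in\sigma(C)\subseteq V\cap R^j(y)\subseteq V\cap R^{2j}(y_0).
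\]
Let $C'$ be an irreducible component of $V\cap R^{2j}(y_0)$ containing $\sigma(C)$. It is defined over $k_1$ and it contains $y$, so it contains $C$. By maximality $C'=C$. Thus $\sigma(C)\subseteq C$, and equality holds for dimension reasons. In particular $y_0\in\sigma(C)\subseteq R^j(y)$. The closed set $R^{-j}(y_0)$ is defined over $k_1$ and contains $y$, hence it contains $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmrec}]
Choose $k$ over which $P$ and $R$ are defined. Note that $R^j\subseteq R^{j+1}$ for $j\ge0$. Write $u\sim v$ if $u\to v$ and $v\to u$, denote by $[u]$ the class of $u$ for this equivalence relation, and set
\[
d(u):=\min\{\dim(v/k)\mid v\sim u\}.
\]
Let $\mathcal C$ be a class for the equivalence relation generated by $R$. Choose $u\in\mathcal C$ such that $d:=d(u)$ is as large as possible. We have to show that $\mathcal C=[u]$, namely that $R(u')$ and $R^{-1}(u')$ are contained in $[u]$ for every $u'\in[u]$. By symmetry we only consider $R(u')$. This set is connected and contains $u'$. So it is enough to prove that, if an irreducible component $G$ of $R(u')$ contains a point $z_0\in[u]$, then $G\subseteq[u]$.

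Let $k_1$ be the algebraic closure of $k(u')$ in $\CC$. Then $G$ is defined over $k_1$, and we choose a $k_1$-generic point $z_1$ of $G$. Since $z_1\in\mathcal C$, there is $y_1\sim z_1$ whose $k$-locus $V$ has dimension at most $d$. The $k_1$-locus $\Lambda$ of $(z_1,y_1)$ is contained in $R^j\cap R^{-j}$ for some $j\ge0$. Being projective, it maps onto $G$, so it contains a point of the form $(z_0,y_0)$. Then $y_0\sim z_0\sim u$, whence $\dim(y_0/k)\ge d$. As $y_0\in V$, it follows that $y_0$ is $k$-generic in $V$.

The second projection $C$ of $\Lambda$ is the $k_1$-locus of $y_1$. It contains $y_0$ and it is contained in $V\cap R^{j+1}(u')$. Since $y_0\to u'$, Lemma \ref{return} applies to $C$ and gives $y_1\to y_0$. Therefore
\[
z_1\to y_1\to y_0\to u'.
\]
So $z_1\in R^{-i}(u')$ for some $i\ge0$. This set is defined over $k_1$, hence it contains $G$. As $G\subseteq R(u')$, we conclude that $G\subseteq[u']=[u]$.
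\end{proof}

For correspondences which do not contain the diagonal we have the following structure result, whose proof is given in Appendix \ref{app:fib}.

\begin{prop}\label{fibration}
Let $R$ be a biconnected and dominant correspondence from a smooth projective variety $P$ to itself. Then there are a dense open subset $U\subseteq P$, a smooth projective morphism $f\colon U\to S$ onto a smooth variety, with connected fibres $F_s:=f^{-1}(s)$, a birational map $g\colon S\dashrightarrow S$ and an integer $N\ge1$ such that
\begin{equation}\label{eq:fib}
R(F_s)=F_{g(s)},\qquad R^{-1}(F_{g(s)})=F_s,\qquad F_s\times F_{g^N(s)}\subseteq R^N
\end{equation}
for every $s$ in a dense open subset of $S$.
\end{prop}

\section{Anticanonical pairs}\label{sec:anti}

An \emph{anticanonical pair} $(P,D)$ consists of a smooth projective variety $P$ and a nonzero effective divisor $D$ such that $\dv\Omega=-D$ for some rational form $\Omega$ of top degree. We use the same symbol for $D$ and for its support. We denote by $\delta_D$ the norm of the canonical section of $\so_P(D)$ with respect to a continuous hermitian metric.

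\begin{definition}
A correspondence $R$ between two anticanonical pairs $(P,D)$ and $(P',D')$ is \emph{bounded} if there is a constant $c$ such that $\delta_D(u)\le c\,\delta_{D'}(u')$ for all $(u,u')\in R$.
\end{definition}

This property is independent of the metrics, it is preserved by composition, and it implies $R^{-1}(D')\subseteq D$. Moreover, let $(p_1,p_2)$ be a morphism from a normal variety to $R$, with $p_1$ and $p_2$ dominant. Then
\begin{equation}\label{eq:effective}
p_1^*D-p_2^*D'\ge0,
\end{equation}
because a locally bounded rational function on a normal variety is regular.

Now let $R$ be a bounded, biconnected and dominant correspondence from $(P,D)$ to itself, and let $f$, $g$ and $N$ be as in Proposition \ref{fibration}. If $s$ is general and $F_{g^N(s)}$ meets $D$, then $F_s\subseteq R^{-N}(D)\subseteq D$, which is absurd. So, after shrinking $S$, we can assume that
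\[
U\cap D=\emptyset.
\]
In particular $\dim S>0$, and the fibres of $f$ have trivial canonical bundle. Set $\FF:=\CC(S)$ and let $e$ be the relative dimension of $f$. For $i\ge0$ we denote by $V_i$ the generic fibre of $g^{-i}\comp f$. It is a smooth projective $\FF$-variety of dimension $e$, and $H^0(V_i,\omega_{V_i})$ has dimension one. The goal of this section is the following result.

\begin{prop}\label{invariance}
In the above setting, assume that some cycle of codimension $e$ on $V_0\times_\FF V_1$ induces a nonzero map $H^0(V_1,\omega_{V_1})\to H^0(V_0,\omega_{V_0})$. Then $R(D)\subseteq D$.
\end{prop}

We first recall some facts about log discrepancies. By a \emph{divisorial valuation} of a function field over $\CC$ we mean a valuation $v=r\ord_E$, where $r\in\QQ_{>0}$ and $E$ is a prime divisor on a smooth model. For a nonzero rational form $\Theta$ of top degree we set $a_\Theta(v):=r(1+\ord_E\Theta)$. By the ramification formula, this number does not change if $\Theta$ is pulled back to a finite extension and $v$ is replaced by one of its extensions. A birational self-map $h$ acts on valuations by $hv:=v\comp h^*$.

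A \emph{log pair} $(S',\Delta)$ is a smooth projective variety together with a $\QQ$-divisor, not necessarily effective. Its \emph{log discrepancy function} sends $r\ord_E$ to $r$ times the log discrepancy of $E$. We need two results about such functions.

\begin{lem}[Ambro]\label{ambro}
For every divisorial valuation $w$ of $\FF$ the minimum
\[
A(w):=\min\{a_\Omega(v)\mid v\text{ is a divisorial valuation of }\CC(P),\ v|_\FF=w\}
\]
exists, and $A$ is the log discrepancy function of a log pair birational to $S$.
\end{lem}

\begin{proof}
Extend $f$ to a morphism $f'\colon P'\to S'$ of smooth projective varieties and set $B':=-\dv_{P'}\Omega$. Then $K_{P'}+B'\sim0$ and $B'$ does not meet the generic fibre, so $f'\colon(P',B')\to S'$ is a $K$-trivial fibration in the sense of \cite{Am}. For a prime divisor $C\subset S'$, the number $A(\ord_C)$ is the largest $t$ such that $(P',B'+tf'^*C)$ is log canonical over the generic point of $C$; it is computed on a log resolution. Hence the discriminant of $f'$ is
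\[
\Delta_{S'}=\sum_C\big(1-A(\ord_C)\big)C.
\]
By \cite[Theorem 0.2]{Am}, the model $S'$ can be chosen in such a way that $K_{S''}+\Delta_{S''}$ is the pullback of $K_{S'}+\Delta_{S'}$ for every proper birational morphism $S''\to S'$. This says that $A$ is the log discrepancy function of $(S',\Delta_{S'})$.
\end{proof}

The next lemma is an instance of the monotonicity of motivic and $p$-adic volumes with respect to canonical divisors (compare \cite{Ba} and \cite{Wa}).

\begin{lem}\label{volume}
Let $B$ be the log discrepancy function of a log pair $(S',\Delta)$, and let $h$ be a birational self-map of $S'$. If $0<B(hw)\le B(w)$ for every divisorial valuation $w$, then $B(hw)=B(w)$ for every $w$.
\end{lem}

\begin{proof}
Choose a smooth projective variety $S''$ with birational morphisms $\mu$ and $h\comp\mu$ to $S'$, and a simple normal crossing divisor $\sum_{j\in I}C_j$ on $S''$ which contains the exceptional loci and the preimages of $\Supp\Delta$ for both morphisms. For $J\subseteq I$ let $C_J^\circ$ be the set of points which lie on $C_j$ exactly for $j\in J$. The pair $(S',\Delta)$ is Kawamata log terminal. By \cite[\S 3]{Ba}, its stringy $E$-function
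\[
\sum_{J\subseteq I}E(C_J^\circ;u,v)\prod_{j\in J}\frac{uv-1}{(uv)^{b_j}-1}
\]
does not depend on the log resolution; here $E$ is the Hodge--Deligne polynomial and $b_j$ is the log discrepancy of $C_j$. So this expression takes the same value for $b_j=B(\ord_{C_j})$ and for $b_j=B(h\ord_{C_j})$. Let $u=v$ be a large real number. Then $E(C_J^\circ;u,v)>0$ whenever $C_J^\circ\ne\emptyset$, so the expression is strictly decreasing in each $b_j>0$. Hence $B(h\ord_{C_j})=B(\ord_{C_j})$ for all $j$. This means that the two crepant pullbacks of $(S',\Delta)$ to $S''$ coincide, and the statement follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{invariance}]
Set $h:=g^N$, and let $T\subseteq P\times P$ be the closure of the union of the products $F_s\times F_{h(s)}$, for general $s$. It is irreducible, with generic fibre $V_0\times_\FF V_N$ over $S$. By \eqref{eq:fib} and Remark \ref{zariski}, it is contained in $R^N$ and it is biconnected. Let $p_1,p_2\colon T^\nu\to P$ be the projections from its normalization. By \eqref{eq:effective} the Cartier divisor
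\[
\Xi:=p_1^*D-p_2^*D
\]
is effective. In the first three steps we show that $\Xi=0$.

\smallskip
\emph{Step 1: $A(hw)\le A(w)$ for every divisorial valuation $w$ of $\FF$.}
The variety $V_i\times_\FF V_{i+1}$ is the base change of $V_0\times_\FF V_1$ along $g^i$. Composing the base changes of the given cycle for $0\le i<N$, we get a cycle on $V_0\times_\FF V_N$ which acts nontrivially on forms of degree $e$. So does one of its components. Such a component dominates both $V_0$ and $V_N$, and it acts by pullback followed by trace. Let $\Gamma$ be a resolution of its closure in $T$. The projections $\gamma_1,\gamma_2\colon\Gamma\to P$ are surjective and generically finite, and we set
\[
\phi:=\gamma_2^*\Omega/\gamma_1^*\Omega\in\CC(\Gamma).
\]
Dividing $\Omega$ by the pullbacks along $f$ and $h^{-1}\comp f$ of a rational form of top degree on $S$, we obtain generators of $H^0(V_0,\omega_{V_0})$ and $H^0(V_N,\omega_{V_N})$. The ratio of their pullbacks to $\Gamma$ is again $\phi$. Therefore the trace $\Tr\phi\in\CC(P)$ with respect to $\gamma_1$ is nonzero.

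Let $t$ be a local equation of $D$. By \eqref{eq:effective} the form $\gamma_1^*t\cdot\gamma_2^*\Omega$ is regular over the domain of $t$. Hence so is its trace $(\Tr\phi)\,t\Omega$. As $t\Omega$ generates $\omega_P$, the function $\Tr\phi$ is regular on $P$. So it is a nonzero constant.

Now let $v$ compute $A(w)$. Since $v(\Tr\phi)=0$, there is an extension $v'$ of $v$ to $\CC(\Gamma)$ along $\gamma_1$ such that $v'(\phi)\le0$. The restriction $v''$ of $v'$ along $\gamma_2$ satisfies $v''|_\FF=hw$, and
\[
A(hw)\le a_\Omega(v'')=a_{\gamma_2^*\Omega}(v')=a_{\gamma_1^*\Omega}(v')+v'(\phi)\le a_\Omega(v)=A(w).
\]

\smallskip
\emph{Step 2: averaging $D$ along the fibres.}
By a \emph{point over $w$} we mean a morphism $u\colon\Spec L\to U$, where $L$ is a field with a real valuation, such that $f\comp u$ is dominant and the valuation restricts to $w$ on $\FF$. We denote by $\ord_uD$ the valuation of a local equation of $D$ at the centre of $u$ in $P$. If $u$ is a point over $w$ and $u'$ is a point over $hw$, then
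\begin{equation}\label{eq:ord}
\ord_{u'}D\le\ord_uD.
\end{equation}
Indeed, $u$ and $u'$ are points of $V_0$ and $V_N$ with values in two valued extensions of $(\FF,w)$. We can embed these in a common algebraically closed valued extension of $(\FF,w)$. Then $(u,u')$ is a point of $T$. It lifts to $T^\nu$, and \eqref{eq:ord} follows from $\Xi\ge0$.

Let $W\subseteq T^\nu$ be the intersection of $2e$ general very ample divisors. It is irreducible of dimension $\dim S>0$, and for $i=1,2$ the map $f\comp p_i\colon W\dashrightarrow S$ is dominant and generically finite. Extend $w$ to an algebraic closure $\overline\FF$. The $\overline\FF$-points of the generic fibre of $f\comp p_i|_W$ give, after composition with $p_i$, finitely many points $u$ over $w$. Let $Q_i(w)$ be the mean of the corresponding numbers $\ord_uD$, and set $Q:=(Q_1+Q_2)/2$.

The function $Q_i$ is given by evaluating $w$ on a fixed $\QQ$-divisor on a smooth projective model of $S$. Indeed, by flattening, there are such a model $S'$ and a projective birational morphism $W'\to W$ for which $f\comp p_i$ induces a finite flat morphism $W'\to S'$. The required divisor is the norm of $p_i^*D|_{W'}$, divided by the degree. Together with Lemma \ref{ambro}, this shows that
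\[
B:=A+Q
\]
is the log discrepancy function of a log pair.

\smallskip
\emph{Step 3: $\Xi=0$.}
By \eqref{eq:ord} we have $Q_i(hw)\le Q_j(w)$ for all $i,j\in\{1,2\}$. So Step 1 gives $B(hw)\le B(w)$. Let $v$ compute $A(hw)$. The generic point of $P$, with the valuation $v$, is a point over $hw$. Hence $v(D)\le Q(w)$ by \eqref{eq:ord}, and
\[
B(w)\ge A(hw)+Q(w)\ge a_\Omega(v)+v(D)>0,
\]
because $a_\Omega(v)+v(D)$ is the log discrepancy of $v$ on the smooth variety $P$. By Lemma \ref{volume} we get $B(hw)=B(w)$. In particular,
\begin{equation}\label{eq:Q}
Q_2(hw)=Q_1(w)\quad\text{for every }w.
\end{equation}
Suppose that $\Xi\ne0$. Then $\Xi$ has dimension $\dim S+2e-1\ge2e$, so it meets $W$. It does not contain $W$, because $U\cap D=\emptyset$. Hence some divisorial valuation of $\CC(W)$ is positive on $\Xi$. Let $w$ be its restriction to $\FF$ along $f\comp p_1$. Every term of the mean $Q_2(hw)$ is at most every term of the mean $Q_1(w)$, and by construction the inequality is strict for at least one pair of terms. This contradicts \eqref{eq:Q}.

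\smallskip
\emph{Step 4: conclusion.}
Since $\Xi=0$, we have $T(D)\subseteq D$. The correspondence $R':=T^{-1}\comp R^N$ is biconnected, and it contains the diagonal because $T\subseteq R^N$. Moreover,
\[
R'^{-1}(D)=R^{-N}(T(D))\subseteq D.
\]
If $u\in D$ and $v\in R'(u)$, then by Theorem \ref{thmrec} we have $v\in R'^{-j}(u)\subseteq D$ for some $j\ge0$. Thus $R'(D)\subseteq D$. It follows that $R^N(D)\subseteq T(R'(D))\subseteq D$, and finally that $R(D)\subseteq R^{-(N-1)}(R^N(D))\subseteq D$.
\end{proof}

\section{Proof of Theorem \ref{thmK}}\label{sec:thmK}

The statement is trivial if $n:=\dim X=0$, so we assume that $n>0$. By \cite{Or} we have $\Phi\iso\Phi_\ke$, and we use the notation of Section \ref{sec:spec}.

Let $\pi_X\colon P_X\to X$ be the bundle of lines in $\omega_X\oplus\so_X$. We write its points as $(x,[a:b])$, with $a\in\omega_X|_x$ and $b\in\CC$. The complement of the divisor $H_X:=\{b=0\}$ is $\kx$. The differential of the tautological $n$-form on $\kx$ is a nowhere vanishing form of top degree, with a double pole along $H_X$. So $(P_X,2H_X)$ is an anticanonical pair. After choosing a hermitian metric on $\omega_X$, we can take
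\begin{equation}\label{eq:delta}
\delta_{2H_X}(x,[a:1])=(1+|a|^2)^{-1}.
\end{equation}
We use similar notation for $Y$. Let $R_\Sigma\subseteq P_X\times P_Y$ be the set of pairs $\big((x,[a:b]),(y,[a':b'])\big)$ such that
\[
a'b=\lambda ab'\quad\text{for some }(x,y,\lambda)\in\Sigma.
\]
It is closed because $\Sigma$ is projective. We define
\[
R_\Phi:=R_\Sigma\cup\Big(H_X\times\big(H_Y\cup\pi_Y^{-1}(Z)\big)\Big).
\]

\begin{lem}\label{RPhi}
The correspondence $R_\Phi$ is bounded, biconnected and dominant.
\end{lem}

\begin{proof}
If $u=(x,[a:1])$, then $R_\Phi(u)$ is the image of $\Sigma_x$ under the map $(x,y,\lambda)\mapsto(y,[\lambda a:1])$. It is nonempty and connected by Lemma \ref{fibres}. If $u\in H_X$, then $R_\Phi(u)=H_Y\cup\pi_Y^{-1}(Z)$, which is connected. This description, together with \eqref{eq:delta} and the fact that $|\lambda|$ is bounded on $\Sigma$, shows that $R_\Phi$ is bounded. Together with Proposition \ref{dominant}, it shows that $R_\Phi$ is dominant.

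If $u'\in H_Y$, then $R_\Phi^{-1}(u')=H_X$. Now let $u'=(y,[a':1])$. The set $R_\Sigma^{-1}(u')$ is the image of
\[
\big\{\big((x,y,\lambda),[a:b]\big)\in\Sigma^y\times_XP_X\mid a'b=\lambda a\big\},
\]
which maps properly onto $\Sigma^y$ with connected fibres. If $y\notin Z$, it follows from Lemma \ref{fibres} that $R_\Phi^{-1}(u')=R_\Sigma^{-1}(u')$ is nonempty and connected. If $y\in Z$, then every connected component of $\Sigma^y$ contains a point with $\lambda=0$, over which $[a:b]=[1:0]$ solves the equation. So every connected component of $R_\Sigma^{-1}(u')$ meets $H_X$, and $R_\Phi^{-1}(u')=R_\Sigma^{-1}(u')\cup H_X$ is connected.
\end{proof}

Next we use the hypothesis $K_X\ge K_Y$ to go back from $P_Y$ to $P_X$. Let $\alpha\colon M\to X$ and $\beta\colon M\to Y$ be birational morphisms such that $K_{M/Y}-K_{M/X}$ is effective. The identification of rational $n$-forms gives a morphism $j\colon\beta^*\omega_Y\to\alpha^*\omega_X$, whose divisor of zeros is $K_{M/Y}-K_{M/X}$. Let $R_j\subseteq P_Y\times P_X$ be the closure of
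\[
\big\{\big((\beta(z),[a:1]),(\alpha(z),[j(z)a:1])\big)\mid z\in M,\ a\in\omega_Y|_{\beta(z)}\big\}.
\]
It is the graph of a birational map, hence it is biconnected and dominant. It is bounded because $|j|$ is bounded on $M$. (In the case needed for Theorem \ref{thmendo}, $R_j$ is just the diagonal.) Therefore
\[
R:=R_j\comp R_\Phi
\]
is a bounded, biconnected and dominant correspondence from $(P_X,2H_X)$ to itself. We use for $R$ the notation of Section \ref{sec:anti}.

\begin{lem}\label{cycle}
The correspondence $R$ satisfies the assumption of Proposition \ref{invariance}.
\end{lem}

\begin{proof}
Let $S_0\subseteq S$ be a dense open subset on which $g$ is an open immersion and \eqref{eq:fib} holds. Set $U_0:=f^{-1}(S_0)$ and $U_1:=f^{-1}(g(S_0))$. For $s\in S_0$, set $F'_s:=R_\Phi(F_s)$. Since all the fibres of $R_\Phi$ and $R_j$ are nonempty, \eqref{eq:fib} implies
\[
R_j(F'_s)=F_{g(s)},\qquad R_j^{-1}(F_{g(s)})=F'_s,\qquad R_\Phi^{-1}(F'_s)=F_s.
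\]
So $U':=\bigcup_{s\in S_0}F'_s$ is the complement of $R_j^{-1}(P_X\setminus U_1)$, and hence it is open. It is contained in $\ky$, because $U_0\subseteq\kx$. The parts of $R_j$ lying over $U'$ and over $U_1$ coincide, and on this part $g^{-1}\comp f$ is constant along the fibres of the projection to $U'$. As $U'$ is normal, $g^{-1}\comp f$ descends to a proper morphism $U'\to S_0$, with connected fibres $F'_s$. Shrinking $S_0$, we can assume that it is smooth. Its generic fibre $V'$ is birational to $V_1$ over $\FF$, and the graph of a birational map induces an isomorphism on regular forms of top degree. So it is enough to find a cycle of codimension $e$ on $V_0\times_\FF V'$ which induces a nonzero map $H^0(V',\omega_{V'})\to H^0(V_0,\omega_{V_0})$.

By \eqref{eq:suppA}, the support of $\ka|_{U_0\times\ky}$ is contained in $U_0\times_{S_0}U'$, which is proper over $U_0$. We restrict $\ka$ to $U_0\times U'$ and, using the projections from $U_0\times U'\times U_0$, we set
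\[
\km:=\R p_{13*}\big(p_{12}^*\ka\otimes p_{32}^*\ka^\vee\big)\in\Db(U_0\times U_0).
\]
The fibre of $\km$ at $(u,u_1)$ is $\R\Hom(\ka_{u_1},\ka_u)$. We now argue as in the proof of the Bondal--Orlov criterion for full faithfulness (see \cite{BO1} and \cite{Br}). By Lemma \ref{orth}, the support of $\km$ is the diagonal. Moreover, at the generic point of the diagonal $\km$ is represented by a complex of free modules in degrees $0,\dots,n+1$. This complex has cohomology of finite length over a regular local ring of dimension $n+1$. By the acyclicity lemma \cite{PS}, its cohomology is concentrated in degree $n+1$, and it is nonzero.

By d\'evissage, $\ka$, $\ka^\vee$ and $\km$ define classes
\[
[\ka]\in K_0(U_0\times_{S_0}U'),\qquad[\ka^\vee]\in K_0(U'\times_{S_0}U_0),\qquad[\km]\in K_0(U_0\times_{S_0}U_0).
\]
We have just seen that $[\km]=\Delta_*\xi$, where $\Delta$ is the diagonal embedding and $\xi\in K_0(U_0)$ has nonzero rank. On the other hand, $[\km]$ is the convolution of $[\ka]$ and $[\ka^\vee]$ relative to $S_0$. Indeed, by additivity it is enough to check this for sheaves on the fibre products. For these it follows from base change, since $(U_0\times_{S_0}U')\times U_0$ and $U_0\times(U'\times_{S_0}U_0)$ meet transversally.

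We restrict these classes to the generic fibres. Their Mukai vectors induce maps in Hodge cohomology
\[
H^*(V_0,\Omega^*_{V_0})\to H^*(V',\Omega^*_{V'})\to H^*(V_0,\Omega^*_{V_0}),
\]
whose composition is the multiplication by $\mathrm{ch}(\xi)$ (see \cite[\S 5.2]{Hu}). As $\mathrm{ch}(\xi)$ is invertible, the second map is surjective. Being induced by an algebraic class, it preserves the difference of the two Hodge degrees. Hence it maps $H^0(V',\omega_{V'})$ onto $H^0(V_0,\omega_{V_0})\ne0$. On these spaces it is induced by the component of codimension $e$ of the Mukai vector, a multiple of which is the required cycle.
\end{proof}

We can now conclude. Proposition \ref{invariance} gives $R(H_X)\subseteq H_X$, that is,
\begin{equation}\label{eq:final}
R_j\big(H_Y\cup\pi_Y^{-1}(Z)\big)\subseteq H_X.
\end{equation}
Since $R_j$ is bounded, $\pi_Y^{-1}(Z)\subseteq R_j^{-1}(H_X)\subseteq H_Y$. This forces $Z=\emptyset$, and so $\Phi$ is an equivalence by Lemma \ref{fibres}.

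Suppose that $j(z)=0$ for some $z\in M$. Choose points $z_i$ converging to $z$ with $j(z_i)\ne0$, and vectors $a_i\in\omega_Y|_{\beta(z_i)}$ with $|j(z_i)a_i|=1$. Then $|a_i|$ tends to infinity, so the corresponding points of $R_j$ accumulate at a point of $H_Y\times\kx$. This contradicts \eqref{eq:final}. Hence $K_{M/X}=K_{M/Y}$, and the proof of Theorem \ref{thmK} is complete.

\begin{cor}\label{minimal}
Let $X$ and $Y$ be birational smooth complex projective varieties, and assume that $K_Y$ is nef. Then every fully faithful exact functor $\Db(X)\to\Db(Y)$ is an equivalence. If such a functor exists, then $K_X$ is nef.
\end{cor}

\begin{proof}
Take a common resolution $\alpha\colon M\to X$, $\beta\colon M\to Y$. The opposite of the divisor $K_{M/Y}-K_{M/X}\sim\alpha^*K_X-\beta^*K_Y$ is $\alpha$-nef, and $\alpha_*(K_{M/Y}-K_{M/X})$ is effective. So $K_X\ge K_Y$ by the negativity lemma \cite[Lemma 3.39]{KM}, and Theorem \ref{thmK} applies.
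\end{proof}

\section{Proof of Theorem \ref{thmendo}}\label{sec:thmendo}

Let $\Phi\colon\Db(X)\to\Db(X)$ be nonzero, full and exact. It is faithful by \cite{COS}, so $\Phi\iso\Phi_\ke$ by \cite{Or}. A Fourier-Mukai functor is fully faithful if and only if the morphism of kernels inducing the unit $\id\to\Phi^R\Phi$ is invertible. It is then an equivalence if and only if the same holds for the counit $\Phi\Phi^R\to\id$. Both conditions are insensitive to extensions of the base field. As $X$ and $\ke$ are defined over a finitely generated field, which embeds in $\CC$, we can assume that the base field is $\CC$, provided we allow $X$ to have several connected components $X_1,\dots,X_r$.

For every $x\in X$ the object $\Phi(\so_x)$ is indecomposable, so its support is nonempty and connected. Hence the part of $\Supp\ke$ lying over $X_i$ is connected, and $\Phi$ maps $\Db(X_i)$ into $\Db(X_{\sigma(i)})$ for some self-map $\sigma$ of $\{1,\dots,r\}$. It is enough to prove that a power of $\Phi$ is essentially surjective, so we can assume that $\sigma\comp\sigma=\sigma$. By Theorem \ref{thmK}, $\Phi$ restricts to an autoequivalence of $\Db(X_{\sigma(i)})$ for every $i$. If $\sigma(i)\ne i$, then $\Phi(\Db(X_i))$ is both contained in $\Db(X_{\sigma(i)})=\Phi(\Db(X_{\sigma(i)}))$ and orthogonal to it, which is absurd. So $\sigma$ is the identity, and $\Phi$ is an equivalence. This proves Theorem \ref{thmendo}.

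\begin{cor}\label{CB}
Let $X$ and $Y$ be smooth projective varieties over a field of characteristic zero. If $\Phi\colon\Db(X)\to\Db(Y)$ and $\Psi\colon\Db(Y)\to\Db(X)$ are fully faithful exact functors, then both are equivalences.
\end{cor}

\begin{proof}
By Theorem \ref{thmendo}, $\Psi\comp\Phi$ and $\Phi\comp\Psi$ are essentially surjective. Hence so are $\Psi$ and $\Phi$.
\end{proof}

\begin{remark}
The proof uses characteristic zero through resolution of singularities, generic smoothness, Chern characters in Hodge cohomology, and the results of \cite{Am} and \cite{Ba}. We do not know whether Theorem \ref{thmendo} holds in positive characteristic.
\end{remark}

\appendix

\section{Proof of Proposition \ref{dominant}}\label{app:dom}

The idea is to detect the $n$ independent deformations of the image of the generic point by a trace, which vanishes on everything supported in smaller dimension. This is in the spirit of Mumford's argument on zero-cycles \cite{Mu} and of Olander's proof of the dimension inequality \cite{Ol}.

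Set $K:=\CC(X)$. For a complex variety $V$, every $\CC$-linear derivation $\partial$ of $K$ extends to an $\so_V$-linear derivation of $\so_{V_K}$. Given an $\so_{V_K}$-module $F$, let $J_\partial F$ be the sheaf $F\oplus F$ with the module structure
\[
c\cdot(s,s'):=(cs,\,cs'+\partial(c)s).
\]
The functorial exact sequence
\begin{equation}\label{eq:jet}
0\to F\to J_\partial F\to F\to0
\end{equation}
defines a morphism $\kappa_\partial(F)\colon F\to F[1]$ for every $F\in\Db(V_K)$. If a quasi-coherent sheaf on $V_K$ is regarded as a quasi-coherent sheaf on $V$ with an action of $K$, then $J_\partial$ modifies only the action of $K$ on $F\oplus F$. So, up to sign, $\kappa_\partial$ is compatible with derived pullbacks and proper pushforwards along morphisms defined over $\CC$, and with tensor products by complexes of vector bundles defined over $\CC$. We fix a $K$-basis $\partial_1,\dots,\partial_n$ of the derivations of $K$, and we set
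\[
\kappa(F):=\kappa_{\partial_1}\comp\cdots\comp\kappa_{\partial_n}\in\Ext^n(F,F).
\]

From now on we consider Higgs pairs on $Y_K$ with values in $\omega_{Y_K}$. For such a pair we define
\[
t(F,\theta):=\int_{Y_K}\mathrm{tr}\big(\theta[n]\comp\kappa(F)\big)\in K,
\]
which is the Serre duality pairing of $\kappa(F)$ and $\theta$.

\begin{lem}\label{additive}
The function $t$ is additive on short exact sequences of Higgs sheaves. For every Higgs pair we have $t(F,\theta)=\sum_i\pm\,t(H^i(F),H^i(\theta))$.
\end{lem}

\begin{proof}
We use the additivity of traces in the filtered derived category \cite[V.3.7]{Il}: if $F$ has a finite filtration with perfect graded pieces, then the trace of a morphism $F\to F\otimes\omega_{Y_K}[n]$ in the filtered derived category is the sum of the traces of the induced morphisms on the graded pieces. Since $J_\partial$ is exact, for every filtered complex $F$ the sequence \eqref{eq:jet} is a sequence of filtered complexes which is exact on graded pieces. So $\kappa(F)$ lifts to the filtered derived category, and it induces $\kappa$ on the graded pieces. The morphism $\theta$ lifts as well, both for the filtration of a Higgs sheaf by a Higgs subsheaf and for the filtration of a complex by its canonical truncations, which is functorial.
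\end{proof}

\begin{lem}\label{vanish}
Let $W\subsetneq Y$ be a closed subset, and let $(F,\theta)$ be a Higgs sheaf supported on $W_K$. Then $t(F,\theta)=0$.
\end{lem}

\begin{proof}
We use induction on $\dim W$, the case $W=\emptyset$ being trivial. The subsheaves obtained by multiplying $F$ by ideals are preserved by $\theta$. So, by Lemma \ref{additive}, we can assume that $W$ is integral and that $F$ is an $\so_{W_K}$-module. Let $\mu\colon W'\to W\subset Y$ be a resolution of singularities, and let $G$ be the underived pullback of $F$ to $W'_K$. Then $\theta$ induces a Higgs pair $(\R\mu_*G,\theta')$. As $W'_K$ is smooth and projective of dimension less than $n$, we have $\kappa(G)\in\Ext^n(G,G)=0$. Hence $\kappa(\R\mu_*G)=0$ and $t(\R\mu_*G,\theta')=0$.

The sheaves $R^i\mu_*G$ for $i>0$, and the kernel and the cokernel of $F\to\mu_*G$, are Higgs sheaves supported on the base change of a proper closed subset of $W$. By induction $t$ vanishes on all of them. So $t(F,\theta)=0$ by Lemma \ref{additive}.
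\end{proof}

We are now ready to prove Proposition \ref{dominant}. Let $\eta\in X_K(K)$ be the point given by the generic point of $X$. The Fourier-Mukai functor $\Phi_K\colon\Db(X_K)\to\Db(Y_K)$ obtained by base change is fully faithful, because its unit is invertible at the level of kernels. It sends $\so_\eta$ to the restriction $\ke_\eta$ of $\ke$ to the generic fibre of $p$.

The class $\kappa_\partial(\so_\eta)\in\Ext^1(\so_\eta,\so_\eta)$ is, up to sign, the tangent vector $\partial$ to $X_K$ at $\eta$. Indeed, for a local function $c$ on $X$, the element $c\otimes1-1\otimes c$ of the maximal ideal acts on $J_\partial\so_\eta$ by $(s,s')\mapsto(0,-\partial(c)s)$. As $\Ext^*(\so_\eta,\so_\eta)$ is the exterior algebra of the tangent space, $\kappa(\so_\eta)\ne0$. It follows that $\kappa(\ke_\eta)=\pm\Phi_K(\kappa(\so_\eta))$ spans the line $\Ext^n(\ke_\eta,\ke_\eta)$.

After trivializing $\omega_X$ at the generic point, $\tau$ restricts to a morphism $\tau_\eta\colon\ke_\eta\to\ke_\eta\otimes\omega_{Y_K}$. It is nonzero, since otherwise $\tau$ would vanish over a nonempty open subset of $X$, against part (1) of Lemma \ref{fibres}. (The proof of that part does not use Proposition \ref{dominant}.) By Serre duality,
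\begin{equation}\label{eq:nonzero}
t(\ke_\eta,\tau_\eta)\ne0.
\end{equation}

Suppose that the proposition is false. Then there is a closed subset $W\subsetneq Y$ such that every irreducible component of $\Sigma$ which maps onto $X$ either is contained in the zero section or maps into $W$. Thus $\spc(\tau_\eta)$ is contained in the union of the zero section and of the preimage of $W_K$. Regard each $(H^i(\ke_\eta),H^i(\tau_\eta))$ as a coherent sheaf on $\Tot(\omega_{Y_K})$, and filter it so that every graded piece has integral scheme-theoretic support. On each graded piece either the Higgs field is zero, or the underlying sheaf is supported on $W_K$. In the first case $t$ vanishes by definition, and in the second one it vanishes by Lemma \ref{vanish}. So $t(\ke_\eta,\tau_\eta)=0$ by Lemma \ref{additive}, which contradicts \eqref{eq:nonzero}.

\section{Proof of Proposition \ref{fibration}}\label{app:fib}

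We compose correspondences until their dimension stabilizes, as in Campana's construction of quotients by chains of subvarieties \cite{Ca}.

Fix a countable algebraically closed field $k\subset\CC$ over which $P$ and $R$ are defined. In this appendix \emph{generic} means $k$-generic, unless another field is specified. We denote by $k_u$ the algebraic closure of $k(u)$ in $\CC$, and we set $m:=\dim P$. Among all the irreducible components of all the correspondences $R^j$, for $j\ge1$, consider those which map onto both factors. Choose one, say $T\subseteq R^N$, whose dimension $m+e$ is as large as possible.

\begin{lem}\label{bound}
Let $u\in P$ be generic, let $j\in\ZZ$, and let $C\subseteq R^j(u)$ be an irreducible closed subset containing a generic point of $P$. Then $\dim C\le e$. If equality holds, $C$ is an irreducible component of $R^j(u)$.
\end{lem}

\begin{proof}
It is enough to prove the inequality when $C$ is an irreducible component of $R^j(u)$. Then $C$ is defined over $k_u$, and a $k_u$-generic point $v$ of $C$ is generic in $P$. The $k$-locus of $(u,v)$ is contained in $R^j$, it maps onto both factors, and it has dimension $m+\dim C$. So $\dim C\le e$ by the choice of $T$.
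\end{proof}

Let $(x,y)$ be a generic point of $T$, and let $G$ be the $k_x$-locus of $y$. It has dimension $e$. We call \emph{leaves} the subvarieties $\sigma(G)\subseteq P$, for $\sigma\in\Aut(\CC/k)$. Every leaf contains a generic point of $P$, and every generic point of $P$ lies on a leaf.

\begin{lem}\label{rect}
For every leaf $F$ there are leaves $F^-$ and $F^+$ such that $F^-\times F$ and $F\times F^+$ are contained in $R^N$.
\end{lem}

\begin{proof}
Let $G'$ be an irreducible component of $T(y)$, and let $z$ be $k_{(x,y)}$-generic in $G'$. Since $y$ is generic in $P$, the variety $G'$ has dimension $e$, it is the $k_y$-locus of $z$, and $(y,z)$ is generic in $T$. Hence there is $\sigma\in\Aut(\CC/k)$ with $\sigma(x,y)=(y,z)$, and it satisfies $\sigma(G)=G'$.

The $k_x$-locus of $z$ contains $G'$ and is contained in $R^{2N}(x)$. By Lemma \ref{bound} it coincides with $G'$, which is therefore defined over $k_x$. Now $\{y\}\times G'\subseteq T$, and $y$ is $k_x$-generic in $G$. So $G\times\sigma(G)\subseteq T$. For a leaf $F=\sigma'(G)$ we can then take $F^\pm:=\sigma'\sigma^{\pm1}(G)$.
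\end{proof}

\begin{lem}\label{finite}
For every leaf $F$ and every $j\in\ZZ$, the set $R^j(F)$ meets only finitely many leaves.
\end{lem}

\begin{proof}
Lemmas \ref{bound} and \ref{rect} are symmetric in $R$ and $R^{-1}$, so we can assume that $j\ge0$. Choose a point $u\in F^-$ which is generic in $P$. If a leaf $F_1$ meets $R^j(F)$, then $F_1^+\subseteq R^{2N+j}(u)$. By Lemma \ref{bound}, $F_1^+$ is an irreducible component of this set, so there are finitely many possibilities for $F_1^+$. For each of them choose a point $u'\in F_1^+$ which is generic in $P$. By Lemma \ref{bound} again, $F_1$ is an irreducible component of $R^{-N}(u')$.
\end{proof}

We now construct the fibration. Let $S$ be a smooth dense open subset, defined over $k$, of the $k$-locus of $[G]$ in the Hilbert scheme of $P$. The generic points of $S$ correspond bijectively to the leaves. We will shrink $S$ several times, always over $k$. First, we can assume that the universal family $\kg\to S$ has integral fibres. Then $\kg$ is a variety, and the projection $\epsilon\colon\kg\to P$ is dominant.

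The morphism $\epsilon$ is quasi-finite at every point $(s,u)$ with $s$ generic. Otherwise there is a curve in $S$ through $s$ which parametrizes subvarieties containing $u$. This curve contains infinitely many generic points of $S$, against the case $j=0$ of Lemma \ref{finite}. As $\kg\to S$ is proper, after shrinking $S$ we can assume that $\epsilon$ is quasi-finite.

Only finitely many leaves meet $G$, so there is a point $u\in G$ which is generic in $P$ and lies on no other leaf. The points of $\epsilon^{-1}(u)$ are generic in $\kg$, hence they lie over generic points of $S$. Therefore $\epsilon^{-1}(u)$ is a single point, and $\epsilon$ is birational. By Zariski's main theorem it is an open immersion. We obtain a projective morphism $f\colon U:=\epsilon(\kg)\to S$ with connected fibres, and we can assume that it is smooth. The leaves are its fibres over the generic points of $S$.

\begin{lem}\label{inleaf}
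Let $C\subseteq P$ be a connected closed subset which meets a leaf $F$ and meets only finitely many leaves. Then $C\subseteq F$.
\end{lem}

\begin{proof}
Let $C_0$ be an irreducible component of $C$ which meets $F$. The irreducible closed subset $f(C_0\cap U)$ of $S$ contains at least one, but only finitely many, generic points of $S$. Hence it is a point, and $C_0\subseteq F$. We conclude because $C$ is connected.
\end{proof}

Let $F$ be a leaf. The closed set $R(F)$ is connected. Since $R$ is dominant, it contains a generic point of $P$, and so it meets a leaf $F_1$. By Lemmas \ref{finite} and \ref{inleaf} we have $R(F)\subseteq F_1$, and in the same way $R^{-1}(F_1)\subseteq F$. Both inclusions are equalities, because all the fibres of $R$ are nonempty. Exchanging $R$ and $R^{-1}$, we see that $F\mapsto F_1$ is a permutation of the leaves.

We have thus obtained an $\Aut(\CC/k)$-equivariant permutation $s\mapsto s_1$ of the generic points of $S$. The points $s$ and $s_1$ have the same stabilizer, so $k(s)=k(s_1)$. Hence the permutation is induced by a birational map $g\colon S\dashrightarrow S$ defined over $k$. For generic $s$ the first two equalities in \eqref{eq:fib} hold by construction. The inclusion holds by Lemma \ref{rect}, since $F_s^+\subseteq R^N(F_s)=F_{g^N(s)}$ forces $F_s^+=F_{g^N(s)}$. Finally, the set of points $s$ which satisfy \eqref{eq:fib} is constructible and defined over $k$. As it contains a generic point, it contains a dense open subset of $S$. This proves Proposition \ref{fibration}.

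\end{document}
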